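\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\def\e{\varepsilon}
\def\vt{\vartheta}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\EE{{\mathbb E}}
\def\1{\mathbf{1}}
\def\vol{\operatorname{vol}}
\def\dist{\operatorname{dist}}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{Return Time Statistics via Accessibility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that every accessible, center bunched, volume preserving $C^2$
partially hyperbolic diffeomorphism has exponential return time statistics,
and Poisson statistics for successive visits, around every non-periodic point.
Nothing is assumed about decay of correlations, center Lyapunov exponents or
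the existence of a center foliation. The method also gives the limit laws at
periodic points and the logarithm law for hitting times at every point.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}
The times at which an orbit visits a small set are among the finest
statistical features of a dynamical system. Let $f$ be a transformation of a
$d$-dimensional manifold $M$ with an ergodic invariant probability $m$. For a
ball $U$, let $m_U$ be the conditional measure on $U$ and $\tau_U(x)$ the
least $n\ge1$ with $f^nx\in U$. The system has {\it exponential statistics}
around a point if
\[
m\big(\tau_U>t/m(U)\big)\to e^{-t}\qquad\hbox{and}\qquad
m_U\big(\tau_U>t/m(U)\big)\to e^{-t}
\]
as $U$ shrinks to that point. Since the work of Pitskel~\cite{Pi} and
Hirata~\cite{Hi} on uniformly hyperbolic systems, two questions have guided
the subject:
\begin{enumerate}
\item How much hyperbolicity does the exponential law require?
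\item Does it follow from a qualitative property of the system, with no prior
estimate of the rate of mixing?
\end{enumerate}
Three lines of work bear on these questions.

The first starts from decay of correlations. Hirata, Saussol and
Vaienti~\cite{HSV} reduced the exponential law to a comparison of $m_U$ with
$m$. Poisson laws for balls were then obtained for Young towers with
exponential tails~\cite{CC} and with polynomial tails~\cite{HW,PeS,BS}.

The second is inducing. Bruin, Saussol, Troubetzkoy and Vaienti~\cite{BSTV}
showed that a map has the same statistics as its first return maps. This
removes the need for a rate when a hyperbolic first return map can be found;
see also Bruin and Todd~\cite{BT}. Inducing cannot, however, remove a zero
Lyapunov exponent.

The third deals with neutral directions. Dolgopyat~\cite{Do} proved the
Poisson law for partially hyperbolic maps whose unstable leaves equidistribute
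exponentially fast. Dolgopyat, Fayad and Liu~\cite{DFL} derived it from
exponential mixing of all orders, and Auer~\cite{Au} treated certain products
and skew products with a factor or fiber of that kind. Neutral directions are
a real obstacle: Galatolo, Rousseau and Saussol~\cite{GRS} found polynomially
mixing toral extensions of hyperbolic maps for which the exponential law fails.

For ergodicity, the qualitative property which compensates for neutral
directions is well known. It is {\it accessibility}: any two points can be
joined by a path made of pieces of stable and unstable leaves. Following Brin
and Pesin~\cite{BP}, Grayson, Pugh and Shub~\cite{GPS} and Pugh and
Shub~\cite{PS}, Burns and Wilkinson~\cite{BW} proved that accessible, center
bunched, volume preserving $C^2$ diffeomorphisms are ergodic.

We show here that the same hypotheses give the exponential law. For every
small ball $U$ of radius $r$, Theorem~\ref{main} yields
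\[
\sup_{t\ge0}\big|m_U\big(\tau_U>t/m(U)\big)-e^{-t}\big|
\le C\big(r^\kappa+\vt^{\tau(U)}\big),
\]
where $\kappa>0$, $\vt<1$ and $\tau(U)=\min_U\tau_U$. There are similar bounds
for hitting times and for the Poisson approximation of successive visits. The
right side tends to zero at every non-periodic point. The center may have any
dimension, it may carry zero exponents, and it need not be integrable. By the
known density theorems for accessibility~\cite{DW,RRU}, the exponential law
therefore holds on a $C^1$-open and dense set of volume preserving center
bunched $C^2$ diffeomorphisms, and on a $C^\infty$-dense set when the center
is one-dimensional.

The difficulty is one of scale. We must show that orbits of length slightly
less than $r^{-d}$ are equidistributed at resolution $r$
(Section~\ref{abstract}), so a polynomial bound with a worse exponent would
not do. Over such a time, Hopf's argument shows that ergodic averages are
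nearly constant along stable and unstable leaves outside a set of measure
about $r^d$. A path can be pushed off this set. But the foliations are only
H\"older continuous, so the endpoint of the path may then move by much more
than $r$.

Our main step (Section~\ref{robust}) shows that accessibility survives the
removal of such a set, with precision better than $r$ and with bounded
distortion along the center. The precision is improved one scale at a time,
somewhat as in the Solovay--Kitaev argument~\cite{Ki}. At each scale the only
obstruction is a rapidly oscillating phase which is constant along typical
paths, and a winding number argument rules it out. The local geometry needed
for this is in Section~\ref{bunched}, and the limit laws are deduced in
Section~\ref{statistics}.

Center bunching enters only through the linear holonomies of
Section~\ref{bunched}. We do not know whether it can be dropped.

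\section{Statistics via ergodic averages: an abstract theorem}\label{abstract}

Let $f$ be an invertible transformation preserving a probability $m$, and
write $\A_N\phi=\frac1N\sum_{n=0}^{N-1}\phi\circ f^n$. Fix a set $U$ with
$\mu=m(U)>0$. Given $0=t_0\le\dots\le t_q$, the {\it visit vector} of a point
lists the numbers of its visits to $U$ during the time intervals
$(t_{i-1}/\mu,t_i/\mu]$.

\begin{theorem}\label{criterion}
Suppose that a probability density $\phi$, integers $n_0\le N$ and a number
$\delta>0$ satisfy:
\begin{enumerate}
\item $\|\A_N\phi-1\|_1\le\delta$ and $N\mu\le\delta$;
\item $|\int F\,dm_U-\int F\phi\,dm|\le\delta$ for every $[0,1]$-valued $F$
which depends only on the visits to $U$ at times greater than $n_0$;
\item $m_U(\tau_U\le n_0)\le\delta$.
\end{enumerate}
Then, under both $m$ and $m_U$, the event $\tau_U>t/\mu$ has probability
$e^{-t}+O(\delta)$, uniformly in $t$. The visit vector is within
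$O(q(1+t_q)\delta)$, in total variation, of a vector of independent Poisson
variables with means $t_i-t_{i-1}$. The implied constants are absolute.
\end{theorem}

\begin{proof}
By (1), $|\int(\A_NG)\phi\,dm-\int G\,dm|\le\delta$ whenever $|G|\le1$. Take
for $G$ the indicator of a visit during $(k-N,k+N]$. Then $\A_NG=1$ at every
point with a visit during $(k,k+N]$. Such points therefore have
$\phi m$-measure at most $3\delta$, for every $k$.

For integers $0=k_0\le\dots\le k_q$ let $V_k$ count the visits during the
intervals $(k_{i-1},k_i]$. Let $F=g(V_k)$ with $0\le g\le1$, and let $F'$ be
the same function with the visits up to time $n_0$ ignored. Then $F'=\A_NF$
unless there is a visit during some $(k_i,k_i+N]$. Hence, using (1) only,
\begin{equation}\label{spread}
\Big|\int F'\phi\,dm-\int F\,dm\Big|\le(3q+4)\delta .
\end{equation}
By (2) and (3), the laws of $V_k$ under $m_U$ and $m$ differ by
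$O(q\delta)$.

The rest is the comparison argument of~\cite{HSV}. Increasing
$k_1,\dots,k_q$ by one replaces $V_k$ by $(V_k+(\1_U,0,\dots,0))\circ f$. Up
to $O(q\mu\delta)$ in total variation under $m$, this adds an independent
Bernoulli variable of mean $\mu$ to the first coordinate. By induction on
$k_q$, the law of $V_k$ is within $O(qk_q\mu\delta)$ of a product of binomial
laws, which gives the Poisson approximation. Finally,
$p_k=m(\tau_U>k)$ satisfies
\begin{equation}\label{recursion}
p_{k+1}=p_k-\mu\,m_U(\tau_U>k).
\end{equation}
Thus $p_{k+1}=(1-\mu)p_k+O(\mu\delta)$, and $p_k=(1-\mu)^k+O(\delta)$.
\end{proof}

\section{Center bunched diffeomorphisms}\label{bunched}

From now on $M$ is a closed connected manifold of dimension $d$, and $f$ is a
$C^2$ diffeomorphism preserving a smooth probability volume $m$.

\begin{definition}
We call $f$ {\em center bunched} if there are an invariant splitting
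$TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles, a Riemannian metric, and
continuous positive functions with
\[
\nu,\hat\nu<1,\qquad \nu<\gamma<\hat\gamma^{-1}<\hat\nu^{-1},\qquad
\nu,\hat\nu<\gamma\hat\gamma,
\]
such that unit vectors satisfy $|Dfv|<\nu$ on $E^s$,
$\gamma<|Dfv|<\hat\gamma^{-1}$ on $E^c$, and $|Dfv|>\hat\nu^{-1}$ on $E^u$.
\end{definition}

This is the definition of~\cite{BW}. Write $d_s,d_c,d_u$ for the dimensions,
and let $*$ stand for $s$ or $u$. We use the following classical
facts~\cite{BP,HPS,PSi,PSW}. The bundles are H\"older continuous. The bundle
$E^*$ is tangent to an invariant foliation $W^*$ with uniformly $C^2$ leaves,
and the leaf balls $W^*_R(x)$ depend H\"older continuously on $x$. In a
foliation box, the conditional measures of $m$ on the plaques have densities
with respect to the leaf volume $m^*$. For $W^s$, the ratio of the densities
at $y$ and $x$ is
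\begin{equation}\label{density}
\prod_{n\ge0}\frac{|\det Df|_{E^s}(f^ny)|}{|\det Df|_{E^s}(f^nx)|},
\end{equation}
a positive H\"older function of the pair $(x,y)$; similarly for $W^u$. In
particular the measure $dm(x)\,dm^*(y)$ on pairs in a common local leaf
changes by a bounded factor when $x$ and $y$ are exchanged. We refer to this
as {\it symmetry}.

We rescale the metric so that each ball of radius $10$ lies well inside one of
finitely many foliation boxes with nearly flat plaques. We embed $M$
isometrically in some $\RR^{\bar d}$ and extend $f$ to a $C^2$ map whose
derivative on $M$ kills normal vectors. Let $\pi^s_x,\pi^c_x,\pi^u_x$ be the
projections of $\RR^{\bar d}$ associated with the splitting and the normal
space. Linear maps on $E^c_x$ are compared as matrices, after composing with
$\pi^c_x$. For a tangent vector $v$, the point $\exp_xv$ is written $x+v$.
The letters $C,c$ denote positive constants independent of the small scales
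under discussion, and $a\asymp b$ means $ca\le b\le Ca$.

We state everything for $W^s$; the unstable versions follow by passing to
$f^{-1}$. Let $\Gamma$ be the maximum of $\hat\gamma^{-1}$ and a constant
slightly larger than $1$. We may take $\nu,\gamma,\Gamma$ smooth and find
$\vt<1$ with
\[
\nu\le\vt,\qquad \Gamma\ge1/\vt,\qquad \nu\Gamma\le\vt\gamma,
\]
such that $\gamma/\vt\le|Dfv|\le\vt\Gamma$ for unit vectors of $E^c$, and
$|Dfv|\ge\Gamma/\vt$ for those of $E^u$. Put $x_k=f^kx$ and
$\nu_k=\nu(x_0)\cdots\nu(x_{k-1})$, and define $\gamma_k,\Gamma_k$ likewise.
If $y\in W^s_3(x)$, these products are comparable at $x$ and $y$, and
$|y_k-x_k|\le C\nu_k$.

\subsection{Holonomies and Hopf's argument}
The existence of the following holonomies is known; see Saghin~\cite{Sa}. We
include the proof because we need the estimates.

\begin{lemma}\label{holonomy}
For $y\in W^s_3(x)$ there is a unique linear map $H_{xy}:E^c_x\to E^c_y$ with
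\[
|Df^k_xv-Df^k_yH_{xy}v|\le C\vt^{k/2}\gamma_k|v|\qquad(k\ge0).
\]
It is H\"older continuous in $(x,y)$, $H_{xx}$ is the identity, and
$H_{yz}H_{xy}=H_{xz}$.
\end{lemma}

\begin{proof}
Let $|v|=1$ and $v_k=Df^k_xv$. Since $Df$ is Lipschitz,
$v_{k+1}=Df_{y_k}v_k+g_k$ with $|g_k|\le C\nu_k\Gamma_k\le C\vt^k\gamma_k$.
Split this recursion along the orbit of $y$. Summing forwards, the normal and
stable components of $v_k$ are $O((k+1)\vt^k\gamma_k)$. As
$|v_k|\le\Gamma_k$, we may sum backwards for the unstable component, which is
$O(\vt^k\gamma_k)$. The vectors $Df^{-k}\pi^c_{y_k}v_k$ have increments
$O(\vt^k)$. Their limit $H_{xy}v$ satisfies the required bound, again by
summing backwards. Center vectors grow at least like $\gamma_k$, which gives
uniqueness and the two identities. The $k$-th approximation is H\"older in
$(x,y)$ with constant $C^k$ and the convergence is exponential, so the limit
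is H\"older.
\end{proof}

Let $\EE^*$ denote conditional expectation on the plaques of a foliation box
of $W^*$. The next lemma is Hopf's argument in finite time.

\begin{lemma}\label{hopf}
Let $\Phi$ be supported well inside a box, with supremum and Lipschitz constant
at most $K\ge2$. Then
\[
\|\A_N\Phi\|_1\le\|\EE^*\Phi\|_1+C\|\Phi\|_2\Big(\frac{\log(KN)}N\Big)^{1/2}
+\frac1N .
\]
\end{lemma}

\begin{proof}
Take a bounded $\zeta\ge0$, H\"older along plaques and vanishing near their
boundaries, with $\EE^s\zeta=1$ on the plaques that meet the support of $\Phi$.
Then $\Psi=\Phi-\zeta\,\EE^s\Phi$ satisfies $\EE^s\Psi=0$,
$\|\Psi\|_2\le C\|\Phi\|_2$ and $\|\Phi-\Psi\|_1=\|\EE^s\Phi\|_1$. It is
H\"older along stable leaves with constant $CK$. Hence
$|\int\Psi\cdot\Psi\circ f^n\,dm|\le\min(\|\Psi\|_2^2,CK^2\vt^{cn})$. Summing
these correlations bounds $\|\A_N\Psi\|_2$.
\end{proof}

\subsection{Sheets}
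In place of center-stable manifolds we use thin Bowen balls, in the spirit of
the juliennes of~\cite{GPS,PS,BW}. Fix small $c_0,\beta>0$ and put
$\alpha=\beta^3$. Given a small scale $\e$, let $n=n(x)$ be the least integer
with $\e\Gamma_n\ge\e^\beta$. Then $n\asymp|\log\e|$, with constants
independent of $\beta$. For a constant $K\ge1$, the {\it sheet} $S_K(x)$
consists of the points $z\in B(x,\e^{1-\alpha})$ with
\[
|z_k-x_k|<c_0\quad(0\le k\le n),\qquad |z_n-x_n|<K\e^\beta .
\]
Let $\chi_x(z)=1-\e^{-\beta}|z_n-x_n|$ on $S_1(x)$ and $\chi_x=0$ elsewhere.
Put $I(x)=\e^{\beta d_u}/|\det Df^n|_{E^u}(x)|$.

\begin{lemma}\label{sheets}
The following hold for small $\e$, also if $n(x)$ is changed by a bounded
amount.
\begin{enumerate}
\item If $z\in S_K(x)$, then $|z_k-x_k|\le C\e^{1-\alpha}\Gamma_k$ for
$k\le n$, and $|\pi^u_x(z-x)|\le\e^{1+\beta^2}$. Moreover $I(z)\asymp I(x)$
and $x\in S_{CK}(z)$.
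\item If an unstable plaque $W$ meets $B(x,\e^{1-\alpha/2})$, then
$m^u(W\cap S_K(x))\asymp I(x)$ and
$\int_W\chi_x\,dm^u=c_uI(x)(1+O(\e^{\beta^2}))$, where $c_u$ depends only on
$d_u$.
\item Let $y\in W^s_2(x)$, so that $n(y)=n(x)+O(1)$, and use $n(x)$ at both
points. If $z\in S_K(x)$ and $|z-x|\le\e^{1-\alpha/2}$, then $W^s_3(z)$ passes
within $O(\e^{1+\beta^2})$ of
\[
y+H_{xy}\pi^c_x(z-x).
\]
Its points $z'\in B(y,\e^{1-\alpha})$ lie in $S_{K+1}(y)$ and satisfy
$\chi_y(z')=\chi_x(z)+O(\e^\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use a standard estimate. Suppose that linear maps $L_k$ preserve a uniform
splitting, contract one summand by $\vt$ and expand the other by $1/\vt$. If
$|w_{k+1}-L_kw_k|\le c|w_k|+B\vt^k$ with $c$ small, then
\begin{equation}\label{dichotomy}
|w_k|\le C\big(\vt^{k/2}(|w_0|+B)+\vt^{(n-k)/2}|w_n|\big)
\qquad(0\le k\le n).
\end{equation}
To see this, sum the contracted component forwards and the expanded one
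backwards, and absorb the terms containing $c$.

(1) Let $\Delta_k=z_k-x_k$. Apply \eqref{dichotomy} to $\Delta_k/\Gamma_k$,
with $E^u$ as the expanded summand. This gives
$|\Delta_k|\le C\e^{1-\alpha}\Gamma_k\le C\e^{\beta-\alpha}\vt^{n-k}$.
Bounded distortion gives $n(z)=n(x)+O(1)$ and the last two assertions. For
$k\le k_1=\lfloor c_1|\log\e|\rfloor$, with $c_1$ small and independent of
$\beta$, we have
\begin{equation}\label{linear}
\Delta_k=Df^k_x\Delta_0+O(\e^{3/2}).
\end{equation}
Taking $k=k_1$ shows that
$|\pi^u_x\Delta_0|\le C\e^{1-\alpha}\vt^{k_1}\le\e^{1+\beta^2}$.

(2) Follow the plaque under iteration, and let $p_k$ be its point with
$\pi^u_{x_k}(p_k-x_k)=0$. Since $|p_{k+1}-fp_k|\le C|p_k-x_k|^2$, induction
gives $|p_k-x_k|\le C\vt^{k/2}\Gamma_k\e^{1-\alpha/2}$. For small $\beta$,
then, $|p_n-x_n|\le\e^{2\beta}$. Thus $f^n$ maps $W\cap S_K(x)$ onto a nearly
flat disc which crosses $B(x_n,K\e^\beta)$ within $\e^{2\beta}$ of its center.
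By (1), the unstable Jacobian of $f^n$ on $W\cap S_K(x)$ agrees with its value
at $x$ up to a factor $1+O(\e^{\beta^2})$. Now change variables.

(3) The assertions about $z'$ follow from
$|z'_k-y_k|\le\min(C^k\e^{1-\alpha},|\Delta_k|+C\nu_k)$ and
$|z'_n-z_n|+|y_n-x_n|\le C\nu_n\le\e^{2\beta}$. Suppose first that such a point
$z'$ exists. Put $\Delta'_k=z'_k-y_k$ and $w_k=\Delta'_k-\Delta_k$. Since $f$
is $C^2$, part (1) gives
\[
|w_{k+1}-Df_{x_k}w_k|\le C(|\Delta_k|+|\Delta'_k|)(|w_k|+\nu_k)
\le c|w_k|+C\e^{1-\alpha}\vt^k\gamma_k .
\]
Also $|w_n|\le C\nu_n\le C\e^{1-\beta}\vt^n\gamma_n\le\e\vt^{n/2}\gamma_n$.
Apply \eqref{dichotomy} to $w_k/\gamma_k$, now with $E^c\oplus E^u$ expanded.
We obtain
\[
|w_k|\le C\e^{1-\alpha}\vt^{k/2}\gamma_k .
\]
Take $k=\lfloor c_2k_1\rfloor$ with $c_2$ small. The same bound then holds for
the error in \eqref{linear}, and for the stable and unstable components of
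$Df^k_x\Delta_0$ and $Df^k_y\Delta'_0$. It therefore holds for
$Df^k_x\pi^c_x\Delta_0-Df^k_y\pi^c_y\Delta'_0$. By Lemma~\ref{holonomy},
\begin{equation}\label{slide}
|\pi^c_y(z'-y)-H_{xy}\pi^c_x(z-x)|\le C\e^{1-\alpha}\vt^{k/2}\le\e^{1+\beta^2}.
\end{equation}

It remains to find $z'$. Move $y$ along the leaf, starting from $x$, and let
$z'\in W^s_3(z)$ satisfy $\pi^s_y(z'-y)=0$. As long as
$|z'-y|<\e^{1-\alpha}$, part (1) and \eqref{slide} give
$|z'-y|\le C\e^{1-\alpha/2}$. By continuity this persists for all $y$.
\end{proof}

In $B(x,\e^{1-\alpha})$, the plaques of $W^*$ lie within $\e^{1+\beta^2}$ of
planes parallel to $E^*_x$, and all densities are constant up to a factor
$1+O(\e^{\beta^2})$. We call this {\it local linearity}. Together with
parts (1) and (2) it gives, by integration over unstable plaques,
\begin{equation}\label{volume}
m\{z\in S_K(x):(\pi^s_x+\pi^c_x)(z-x)\in\Omega\}\asymp I(x)\vol\Omega .
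\end{equation}
Here $\Omega$ is any product of a stable ball and a center ball, of radii at
least $\e^{1+\alpha}$, which lies within $\e^{1-\alpha/3}$ of the origin.

\section{Accessibility outside a small set}\label{robust}

From now on $f$ is center bunched and accessible. For small $r$ put
\[
\ell=r^{-\kappa},\quad \lambda=\ell^{10d},\quad \Lambda=\lambda^{3d^2},\quad
\rho=\lambda^{-C_0},\quad \e_j=\lambda^{j-1}r .
\]
We choose first $C_0$ large, then $\kappa$ small, and finally let $r\to0$.
Only indices $j\ge0$ with $\e_j\le\rho$ are used; their number is bounded
independently of $r$. We will meet errors of relative size $\lambda^C\rho^c$,
with exponents independent of $C_0$ and $\kappa$. The choice of $C_0$ makes
them smaller than $\lambda^{-10}$, and we call them {\it negligible}.

Small displacements near $x$ are measured by the norm
\[
\|w\|=|\pi^c_xw|+|w|/\Lambda .
\]
Its dependence on $x$ is negligible at the distances considered. A {\it leg}
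is a pair $(x,y)$ with $y\in W^*_1(x)$. All the legs in this section are within
$o(1)$ of legs of length at most $1/2$.

\begin{definition}
Given a set $\B_j\subset M$, a {\em $j$-chain} is a sequence $z_0,\dots,z_l$ in
which each step is either a leg with both ends outside $\B_j$, or a {\em jump}
to an arbitrary nearby point. Its {\em cost} is
\[
l+\e_j^{-1}\sum_{\rm jumps}\|z_{i+1}-z_i\| .
\]
Composing $H_{z_iz_{i+1}}$ for legs and $\pi^c_{z_{i+1}}$ for jumps gives maps
$A_i:E^c_{z_0}\to E^c_{z_i}$. The {\em holonomy} of the chain is $A_l$, and
its {\em offset} is
\[
o=\sum_{\rm jumps}A_i^{-1}\pi^c_{z_i}(z_{i+1}-z_i)\in E^c_{z_0}.
\]
We require that the cost be at most $\ell^3$, and that all $A_i^{\pm1}$ be
bounded independently of $r$.
\end{definition}

\begin{theorem}\label{access}
Let $\B_0$ be any Borel set with $m(\B_0)\le\lambda^{4d^2}\e_0^d$. There is a
point $\bar x$ such that:
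\begin{enumerate}
\item every $y\in M$ is reached from $\bar x$ by a $0$-chain of cost at most
$\ell$;
\item if $y=\bar x+v$ with $v\in E^c_{\bar x}$ and $|v|\le\e_1$, the holonomy
of this chain can be taken within $1/\lambda$ of the identity.
\end{enumerate}
The bounds are uniform in $\B_0$.
\end{theorem}

The proof needs four lemmas. The first two turn a chain into one with smaller
jumps, at the price of moving its endpoint. The other two serve to move the
endpoint back.

\subsection{Sliding a chain}

\begin{lemma}\label{badsets}
There are sets $\B_j$, $j\ge1$, with $m(\B_j)\le\lambda^{d-1/2}m(\B_{j-1})$
and the following property. Let $(x,y)$ be a leg of $W^*$ with ends outside
$\B_j$. Let $v\in E^c_x$, $a\in E^*_x$ and $a'\in E^*_y$ satisfy
$\|v\|,\|a\|,\|a'\|\le\ell^4\e_j$. Then there is a leg $(z,z')$ of $W^*$ with
ends outside $\B_{j-1}$ such that
\[
\|z-x-v-a\|\le\e_{j-1},\qquad \|z'-y-H_{xy}v-a'\|\le\e_{j-1}.
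\]
\end{lemma}

\begin{proof}
Use sheets of scale $\e=\e_j$. For a large constant $K$ let
$Z(x)=\{z\in S_K(x):\|z-x\|\le K\ell^4\e\}$. By \eqref{volume},
$m(Z(x))\asymp I(x)\Lambda^{d_s}(\ell^4\e)^{d_s+d_c}$. By
Lemma~\ref{sheets}(1), if $z\in Z(x)$ then $x$ lies in the set $Z(z)$ defined
with a larger constant. Hence
\begin{equation}\label{overlap}
\int\frac{\1_{Z(x)}(z)}{m(Z(x))}\,dm(x)\le C\qquad\hbox{for all }z.
\end{equation}
Put $x$ in $\B_j$ if the proportion of $\B_{j-1}$ in $Z(x)$, or in its
counterpart for $f^{-1}$, exceeds $c_3(\ell^4\lambda)^{1-d}$, where $c_3$ is a
small constant. The bound on $m(\B_j)$ follows from \eqref{overlap} and
Markov's inequality.

Now let $(x,y)$ be a stable leg as in the statement. Let $Y$ be the set of
$z\in S_1(x)$ with $\|z-x-v-a\|\le c\e_{j-1}$. Since $d_s+d_c\le d-1$,
\eqref{volume} gives $m(Y)\ge c(\ell^4\lambda)^{1-d}m(Z(x))$. By
Lemma~\ref{sheets}(3), for each $z\in Y$ the points $z'\in W^s_3(z)$ which
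satisfy the second inequality lie in $Z(y)$ and have leaf volume
$\asymp(\Lambda\e_{j-1})^{d_s}$. Also $m(Z(y))\asymp m(Z(x))$. By symmetry,
only a proportion $O(c_3)$ of these pairs $(z,z')$ has an end in $\B_{j-1}$.
\end{proof}

The definitions of the parameters give
\begin{equation}\label{small}
m(\B_j)\le r^{1/3}\e_j,\qquad m(\B_j)=o(\Lambda^2\e_{j-1}^d)\quad(j\ge1).
\end{equation}
The first bound also holds for $j=0$. By the second, every $\|\cdot\|$-ball of
radius $\e_{j-1}$ contains a point outside $\B_j$.

\begin{lemma}\label{sliding}
Let $j\ge1$, and consider a $j$-chain from $x$ to $y$ with $l$ steps, holonomy
$A$ and offset $o$. For $v\in E^c_x$ with $|v|\le\ell^3\e_j$, there is a
$(j-1)$-chain from $x+v$ to $y+A(v-o)$ whose cost is $O(l+1)$ and whose
holonomy is within $\lambda^{-2}$ of $A$, provided $l\le\ell^2$.
\end{lemma}

\begin{proof}
Let $o_i$ be the offset of the first $i$ steps, and $v_i=A_i(v-o_i)$. Then
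$|v_i|\le C\ell^3\e_j$. We join $z_i+v_i$ to $z_{i+1}+v_{i+1}$ at bounded cost.
If the step is a leg, Lemma~\ref{badsets} does this with one leg and two jumps.

If the step is a jump $w=z_{i+1}-z_i$, the required displacement is
$\pi^s_{z_i}w+\pi^u_{z_i}w$, up to a negligible error. Jump by at most
$\e_{j-1}$ to a point $z\notin\B_j$. Applied to the trivial stable leg
$(z,z)$, Lemma~\ref{badsets} gives a leg which realizes the stable displacement
up to $O(\e_{j-1})$. Do the same for the unstable displacement.

By H\"older continuity, the linear map attached to each step changes by a
negligible amount. Since the $A_i^{\pm1}$ are bounded, these errors add up to
less than $\lambda^{-2}$.
\end{proof}

\subsection{Producing translations}

\begin{lemma}\label{abelian}
Let $a\ge2\e$ and let $T\subset\RR^n$ consist of vectors of length $O(a)$.
Suppose that $T$ contains a vector within $a/(2n)$ of $au$ for each vector $u$
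of an orthonormal basis. Suppose also that for every $\xi$ with
$1/(2a)\le|\xi|\le1/\e$ there is $\omega\in T$ with
$\dist(\xi\cdot\omega,\ZZ)>1/10$. Then every vector of length at most $a$ is
within $O(\e\log(a/\e))$ of a sum of $O(\log^2(a/\e))$ elements of $\pm T$.
\end{lemma}

\begin{proof}
The $n$ given vectors generate a lattice, and we work on the quotient torus.
Its nonzero characters $\xi$ satisfy $|\xi|\ge1/(2a)$. Start with the
projection $P$ of the uniform probability on the ball of radius $\e$. Its
density with respect to Haar probability is at most $C(a/\e)^n$.

Suppose that $|\hat P(\xi)|>1-c$ for some $\xi\ne0$, with $c$ small. Then
$|\xi|\le1/\e$, and nine tenths of the mass of $P$ lie where $\xi\cdot z$ is
within $1/20$ of a constant modulo $1$. Choose $\omega$ for this $\xi$. The
measures $P$ and $P*\delta_\omega$ are at total variation distance at least
$4/5$. By Pinsker's inequality, replacing $P$ by their average increases the
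entropy by a fixed amount. It does not increase any $|\hat P(\xi)|$, so the
step can be repeated.

The entropy starts above $-C\log(a/\e)$ and is never positive. After
$O(\log(a/\e))$ steps, therefore, $|\hat P(\xi)|\le1-c$ for all $\xi\ne0$. By
Parseval's identity,
\[
\sum_{\xi\ne0}|\hat P(\xi)|^k\le C(1-c)^{k-2}(a/\e)^n<1
\]
for some $k=O(\log(a/\e))$. So $P^{*k}$ has full support. That support lies
within $k\e$ of sums of $O(\log^2(a/\e))$ elements of $T$. Lifting to $\RR^n$
requires $O(\log^2(a/\e))$ lattice generators.
\end{proof}

We next parametrize paths. For small $w\in\RR^{\bar d}$, a leg from $x$ is
traced by the points $z\in W^*_{1/2}(x)$ with $\pi^*_x(z-x)=t\pi^*_xw$,
$0\le t\le1$. Concatenate $p$ such legs, alternately stable and unstable. This
gives paths $z(x,q,t)$, $0\le t\le p$, where $q$ ranges over a small cube
$Q\subset\RR^{\bar dp}$ centered at the origin. The endpoint and the holonomy
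are H\"older in $q$, with some exponent $\theta\le1$.

We fix $p$ so large that the endpoints cover $M$ for every $x$. This is
possible by accessibility. Indeed, by Baire's theorem the endpoints from one
point contain an open set for some $p$, and by compactness every point reaches
this set with a bounded number of legs.

If $x$ has law $m$ and $q$ is uniform in $Q$, then $z(x,q,t)$ has law at most
$Cm$, for every $t$. This follows from symmetry, because a leg followed for
time $t\le1$ spreads a point over a leaf ball of radius $O(t)$ with density
$O(t^{-d_*})$.

Paths to nearby endpoints may have very different holonomies. The following
lemma corrects this. Its proof uses Ruzsa's covering argument~\cite{Ru}. Put
$\rho_0=\rho$ and $\rho_{i+1}=\rho_i^{2\bar dp/\theta}$.

\begin{lemma}\label{frames}
For every $y_*\in M$ there is $i<50d^3$ with the following property. Each
point of $B(y_*,\rho_i)$ is reached from $y_*$ by $O(\ell^{2/5})$ steps, which
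are arbitrary legs or jumps of length at most $\rho_{i+1}$. The partial
holonomies and their inverses are bounded, and the total holonomy is within
$O(\ell^{2/5}\lambda^{-2})$ of the identity.
\end{lemma}

\begin{proof}
Let $F_i\subset GL(E^c_{y_*})$ be the set of holonomies of loops at $y_*$ with
at most $(p+1)(50d^3-i)$ steps and jumps of length at most $\rho_i$. These
sets lie in a fixed compact set. Let $F_i^+$ be the $\lambda^{-2}$-neighborhood
of $F_i$ in a left invariant Riemannian metric. Its Haar measure lies between
$c\lambda^{-2d^2}$ and $C$. As $\lambda^{2d^2/(50d^3)}=\ell^{2/5}$, there is
$i<50d^3$ with $|F_i^+|\le C\ell^{2/5}|F_{i+1}^+|$.

For $y\in V=B(y_*,\rho_i)$ choose a path with $p$ legs from $y_*$ to $y$. Let
$h_y$ be the holonomy of this path followed by the jump back to $y_*$. Then
$h_yF_{i+1}^+\subset F_i^+$. Call $y,y'$ related if $h_yF^+_{i+1}$ meets
$h_{y'}F^+_{i+1}$. A maximal set of pairwise unrelated points has
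$O(\ell^{2/5})$ elements, and every point of $V$ is related to one of them.

If $y,y'$ are related, then $h_{y'}g'g^{-1}h_y^{-1}$ is within
$O(\lambda^{-2})$ of the identity for some $g,g'\in F_{i+1}$. Go from $y$ back
to $y_*$ along the chosen path, around the loop of $g$ backwards, around that
of $g'$, and on to $y'$. This takes $O(1)$ steps, with jumps at most
$\rho_{i+1}$ and holonomy within $O(\lambda^{-2})$ of the identity. Since $V$
is connected, any two of its points are joined by $O(\ell^{2/5})$ such
passages and jumps of length at most $\rho_{i+1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{access}}
{\it Step 1: typical paths.}
Given $\bar x$, call $q\in Q$ {\it typical} if, for every $j$, the path
$z(\bar x,q,\cdot)$ avoids $\B_j$ at integer times and spends time less than
$\e_j$ in $\B_j$. By \eqref{small} and Fubini's theorem, we can fix $\bar x$
so that the atypical $q$ have measure $O(r^{1/3})$. Write
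$y(q)=z(\bar x,q,p)$ and $E=E^c_{\bar x}$.

Since $y(Q)=M$, there are nested dyadic cubes $Q_n\subset Q$ of generation $n$
with $m(y(Q_n))\ge2^{-n\bar dp}$. They shrink to a parameter whose path has
endpoint $y_*$ and holonomy $A_*$, say. Apply Lemma~\ref{frames} at $y_*$ and
put $V=B(y_*,\rho_i)$. Among the $Q_n$ choose a cube $Q_*$ of side
$\asymp\rho_i^{1/\theta}$ whose paths end in $V$ and have holonomy within
$\rho_i$ of $A_*$. Then
\begin{equation}\label{fat}
m(y(Q_*))\ge c\rho_{i+1}^{1/2}.
\end{equation}

Let $J$ be the least index with $\e_J\ge\rho_{i+1}$. For small $\kappa$,
$\rho_{i+1}$ exceeds an arbitrarily small power of $r$. By \eqref{small} and
H\"older continuity, every leg can then be moved by at most $\e_J$ to a leg
with ends outside $\B_J$. Likewise, the endpoints of typical paths from $Q_*$
are $\e_J$-dense in $y(Q_*)$.

\smallskip
{\it Step 2: the induction hypothesis.}
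A {\it state} is an element of $Q\times[0,p]$ or of $V$. Each state has a
position and a frame. For $(q,t)$ these are $z(\bar x,q,t)$ and the holonomy
of the path up to time $t$. For $y\in V$ they are $y$ and $A_*$. Put
$K_j=\ell^{1/2}|\log r|^{3(J-j)}\le\ell$. We prove by descending induction on
$j$:
\begin{quote}
For each state there is a $j$-chain from $\bar x$ to its position, with cost
at most $K_j$ and holonomy within $K_j\lambda^{-2}$ of its frame.
\end{quote}
For $j=J$, take the path itself, or for a state in $V$ the path to $y_*$
followed by the steps of Lemma~\ref{frames}. Then move each leg off $\B_J$.

Assume the statement for some $j\ge1$. Choose a chain for each state $\sigma$,
with holonomy $A_\sigma$ and offset $o_\sigma$. For $\sigma=(q,t)$ with $q$
typical we make a special choice. We follow the path itself to a point outside
$\B_j$ on the current leg, at most time $\e_j$ before $t$, and finish with a
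jump. This jump is along a leaf, so $|o_\sigma|\le C\e_j^2$.

\smallskip
{\it Step 3: translations at $\bar x$.}
Let $a=C_1K_j\e_j$, where $C_1$ is so large that $|o_\sigma|\le a/(10d)$ for
all $\sigma$. Let $C_2$ be another large constant. Call two states
$\sigma,\sigma'$, with positions $y,y'$, {\it adjacent} if $\|y'-y\|\le C_2a$
in the norms at both points, and their frames differ by at most
$\lambda^{-2}$. In that case put
\[
\omega(\sigma,\sigma')=o_\sigma-o_{\sigma'}+A_\sigma^{-1}\pi^c_y(y'-y).
\]
Let $T\subset E$ be the set of these vectors. They have length $O(a)$. For a
unit vector $u\in E$, the states $y_*$ and $y_*+aA_*u$ give an element of $T$
within $a/(2d)$ of $au$.

Let $\omega=\omega(\sigma,\sigma')$ and $|v|\le\ell^2\e_j$. The chain of
$\sigma$, followed by the jump to $y'$, has offset $o_{\sigma'}+\omega$. Slide
it by $v$, and slide the chain of $\sigma'$ by $v-\omega$, using
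Lemma~\ref{sliding}. The two endpoints differ by
$O(K_j\lambda^{-2}\ell^2\e_j)\le\e_{j-1}$. Joining the two chains, we find:
\begin{quote}
$(\dagger)$ The points $\bar x+v$ and $\bar x+v-\omega$ are joined, in either
direction, by a $(j-1)$-chain of cost $O(K_j)$ with holonomy within
$O(K_j\lambda^{-2})$ of the identity.
\end{quote}

\smallskip
{\it Step 4: the winding number.}
We show that $T$ satisfies the last hypothesis of Lemma~\ref{abelian}, with
$\e=\e_{j-1}$. Suppose instead that some $\xi\in E$ with
$1/(2a)\le|\xi|\le1/\e_{j-1}$ has $\dist(\xi\cdot\omega,\ZZ)\le1/10$ for all
$\omega\in T$. Let $n(\sigma,\sigma')$ be the integer nearest to
$\xi\cdot\omega(\sigma,\sigma')$. For three mutually adjacent states the
offsets cancel, so
\[
\omega(\sigma,\sigma')+\omega(\sigma',\sigma'')-\omega(\sigma,\sigma'')
=O(K_j\lambda^{-2}a)=o(\e_{j-1}).
\]
Consequently
\begin{equation}\label{cocycle}
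n(\sigma,\sigma')+n(\sigma',\sigma'')=n(\sigma,\sigma'').
\end{equation}

Regard $(Q_*\times[0,p))\cup V$ as the mapping cylinder of $y:Q_*\to V$. It
retracts by deformation onto the ball $V$, so it is contractible. Each of its
points has a neighborhood consisting of mutually adjacent states. Applying
\eqref{cocycle} to a fine triangulation of a spanning disc, we see that the sum
of $n$ around any finely subdivided loop is zero. We construct a loop for which
it is not.

Work in the exponential chart at $y_*$. By \eqref{fat} and Fubini's theorem,
some line parallel to $A_*\xi$ contains two points of $y(Q_*)$ at distance at
least $c\rho_{i+1}^{1/2}$. This distance is much larger than $a$ and $\e_J$,
which are at most $C\ell\lambda\rho_{i+1}$. By Step 1 there are typical
$q,q'\in Q_*$ such that $y(q')-y(q)$ has the direction of $A_*\xi$ up to
$o(1)$, and $|y(q')-y(q)|/a\to\infty$.

The loop goes up $\{q\}\times[0,p)$, along the segment from $y(q)$ to $y(q')$
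in $V$, down $\{q'\}\times[0,p)$, and back through $Q_*\times\{0\}$. Along the
two typical paths $\omega=o(\e_{j-1})$ for a fine subdivision, by our special
choice of chains. So $n=0$ there. All states in $Q_*\times\{0\}$ are adjacent,
so the last part contributes $n((q',0),(q,0))=0$. Entering and leaving $V$
contributes $O(|\xi|a)$.

Cut the segment into $k$ pieces of length between $C_2a/4$ and $C_2a/2$. Then
$k\to\infty$ as $r\to0$. The states on one piece are mutually adjacent, so by
\eqref{cocycle} each piece counts as a single step. On each piece
\[
\xi\cdot A_\sigma^{-1}\pi^c_y(y'-y)\ge cC_2|\xi|a\ge1,
\]
where $c$ does not depend on $C_2$, and $C_2$ is large. The offsets telescope.
Hence the sum of $n$ around the loop is at least
\[
k\big(cC_2|\xi|a-\tfrac1{10}\big)-O(|\xi|a)>0,
\]
a contradiction.

\smallskip
{\it Step 5: conclusion.}
By Lemma~\ref{abelian} and $(\dagger)$, every point $\bar x+v$ with $v\in E$,
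$|v|\le a$, is reached from $\bar x$ by a $(j-1)$-chain of cost
$O(K_j|\log r|^2)$. Its holonomy is within $O(K_j|\log r|^2\lambda^{-2})$ of
the identity. The partial holonomies stay bounded, because the holonomy is
close to the identity after each use of $(\dagger)$.

Given a state $\sigma$, take $v=o_\sigma$. By Lemma~\ref{sliding} we can
continue from $\bar x+o_\sigma$ to the position of $\sigma$. This proves the
statement of Step 2 for $j-1$. The constants depend on $j$, which is harmless
because $J$ is bounded.

The case $j=0$, for the states $(q,p)$, is assertion (1). The first paragraph
of this step, with $j=1$, gives assertion (2). \qed

\section{Statistics of return times for accessible diffeomorphisms}
\label{statistics}

In this section balls may be taken in any smooth Riemannian metric on $M$.

\begin{theorem}\label{main}
Let $f$ be an accessible, center bunched $C^2$ diffeomorphism preserving a
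smooth probability volume $m$. There are $C,\kappa,r_0>0$ and $\vt<1$ with the
following property. Let $U$ be any ball of radius $r<r_0$, and put
$\delta=C(r^\kappa+\vt^{\tau(U)})$. Then, under both $m$ and $m_U$:
\begin{enumerate}
\item the probability that $\tau_U>t/m(U)$ differs from $e^{-t}$ by at most
$\delta$, for all $t\ge0$;
\item the visit vector is within $q(1+t_q)\delta$, in total variation, of a
vector of independent Poisson variables with means $t_i-t_{i-1}$.
\end{enumerate}
In particular $f$ has exponential hitting and return time statistics, and
Poisson statistics, around every non-periodic point.
\end{theorem}

\underline{Remark:} Center bunching is a $C^1$-open condition, and it holds for
every partially hyperbolic map with one-dimensional center~\cite{BW}.
Accessibility holds on a $C^1$-open and dense set of volume preserving
partially hyperbolic maps~\cite{DW}. For one-dimensional center it holds on a
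$C^1$-open and $C^\infty$-dense set~\cite{RRU}.

\subsection{Equidistribution at scale $r$}
Keep the parameters of Section~\ref{robust}, and let
$N=\lceil r^{-d}/\lambda\rceil$. Put $\eta(w)=\max(0,1-|w|)$. Given a linear
isomorphism $P:\RR^{d_c}\to E^c_x$, let $\phi_{x,P}$ be the probability
density supported near $x$ and proportional to
\[
\eta\big(P^{-1}\pi^c_x(z-x)\big)\;
\eta\Big(\frac{\pi^s_x(z-x)}{\Lambda r}\Big)\;
\eta\Big(\frac{\pi^u_x(z-x)}{\Lambda r}\Big).
\]
Call $P$ {\it admissible} if its singular values lie in $[\e_0,\e_1]$. When $P$
is $b$ times an isometry we write $b$ in place of $P$. Put
$b_1=\lambda^{1/3}\e_0$ and $b_2=\lambda^{2/3}\e_0$.

\begin{proposition}\label{cells}
For every $y\in M$ we have $\|\A_N\phi_{y,b_2}-1\|_1\le\lambda^{-1/4}$.
\end{proposition}

\begin{proof}
Fix a measurable $G$ with $|G|\le1$, and put
$R(x,P)=\int G\,\A_N\phi_{x,P}\,dm$. We first construct a set $\B_0$ as in
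Theorem~\ref{access} such that
\begin{equation}\label{match}
|R(x,P)-R(y,H_{xy}P)|\le C/\lambda
\end{equation}
for every leg $(x,y)$ with ends outside $\B_0$, whenever $P$ and $H_{xy}P$ are
admissible.

Fix a measurable choice of admissible maps $P=P_x$. For $y\in W^s_2(x)$ write
$P'=H_{xy}P$, and use sheets of scale $\e_0$. Define the probability density
$\psi$ like $\phi_{x,P}$, but with the last factor replaced by $\chi_x$. Define
$\psi'$ in the same way from $\phi_{y,P'}$ and $\chi_y$, still using $n(x)$.
By Lemma~\ref{sheets}(1), these are Lipschitz functions with constant at most
$r^{-C}$. Consider the differences
\[
\phi_{x,P}-\psi,\qquad \psi-\psi',\qquad \psi'-\phi_{y,P'} .
\]
In each of them the two terms have proportional plaque integrals, with a factor
independent of the plaque, up to a negligible error in $L^1$. For the first and
third we use unstable plaques, Lemma~\ref{sheets}(1),(2) and local linearity.
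For the second we use stable plaques, Lemma~\ref{sheets}(3), and the H\"older
continuity of \eqref{density}; the errors are integrated with \eqref{volume}.
Since all four functions have integral one, the factors equal $1$ up to
negligible errors. So each difference has negligible conditional expectation on
the plaques in question.

Fix one of the differences, a box and a sign. Consider the pairs $(x,y)$
assigned to this box for which $\int G\,\A_N(\hbox{difference})\,dm$ has this
sign and exceeds $1/\lambda$ in absolute value. Let $X$ be their
$dm\,dm^s$-measure, and let $\Phi$ be the integral of the difference over
them. Then $\|\Phi\|_1\le2X$ and $\|\EE^*\Phi\|_1\le X/(2\lambda)$. Each of
the four densities is at most $C\lambda^d$ times the normalized indicator of a
$\|\cdot\|$-ball of radius $Cr$, or of its intersection with a sheet. The
argument for \eqref{overlap} therefore gives $\|\Phi\|_\infty\le C\lambda^d$.
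By Lemma~\ref{hopf},
\[
\frac X\lambda\le\|\A_N\Phi\|_1\le\frac X{2\lambda}
+C\Big(\frac{\lambda^dX|\log r|}N\Big)^{1/2}+\frac1N,
\]
and so $X\le\lambda^{d+3}/N\le\lambda^{2d+4}\e_0^d$.

With $O(\lambda^{2d^2})$ choices of $P_x$ we approximate every admissible map
to within $\e_0/\lambda$, which changes $R$ by $O(1/\lambda)$. Thus
\eqref{match} holds for all admissible $P$, outside a set of pairs of measure
$O(\lambda^{2d^2+2d+4}\e_0^d)$. Put $x$ in $\B_0$ if the exceptional
$y\in W^s_2(x)$, or their unstable counterparts, have leaf volume exceeding a
small constant. As $d\ge3$, we get $m(\B_0)\le\lambda^{4d^2}\e_0^d$. If a leg
has both ends outside $\B_0$, some third point of the leaf is non-exceptional
for both. The cocycle identity for $H$ then gives \eqref{match}.

Now transport a map $P$, with singular values comparable to $b_1$ or to $b_2$,
along a $0$-chain of cost at most $\ell$. Each leg changes $R$ by
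$O(1/\lambda)$. A jump of norm $k\e_0$ changes the density by
$O((k+1)\lambda^{-1/3})$ in $L^1$. The total change of $R$ is
$O(\ell\lambda^{-1/3})=o(\lambda^{-1/4})$.

Let $R_0=R(\bar x,b_1)$. By Theorem~\ref{access}(2),
$R(\bar x+v,b_1)=R_0+o(\lambda^{-1/4})$ for center vectors with $|v|\le\e_1$.
If $P$ has singular values comparable to $b_2$, then $\phi_{\bar x,P}$ is
within $O(\lambda^{-1/3})$ in $L^1$ of an average of the densities
$\phi_{\bar x+v,b_1}$. So $R(\bar x,P)=R_0+o(\lambda^{-1/4})$ as well. By
Theorem~\ref{access}(1),
\[
R(y,b_2)=R_0+o(\lambda^{-1/4})\qquad\hbox{for every }y\in M.
\]
By local linearity, $\int\phi_{y,b_2}\,dm(y)=1$ up to a negligible error.
Integrating in $y$ thus gives $R_0=\int G\,dm+o(\lambda^{-1/4})$. All bounds
are uniform in $G$, and the proposition follows.
\end{proof}

\begin{lemma}\label{smear}
Let $\Omega\subset T_xM$ be a bounded set of positive volume whose boundary has
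$h$-neighborhoods of volume $O(h)$, and let $U'=\exp_x(r\Omega)$. There are
probability densities $\phi_0,\phi$, supported near $x$, bounded by $Cr^{-d}$
and with Lipschitz constants at most $r^{-C}$, such that
\[
\Big\|\phi_0-\frac{\1_{U'}}{m(U')}\Big\|_1+\|\EE^s(\phi_0-\phi)\|_1
+\|\A_N\phi-1\|_1\le Cr^\kappa .
\]
When $\Omega$ is the unit ball, the constants do not depend on $x$.
\end{lemma}

\begin{proof}
In the chart at $x$, mollify $\1_{U'}/m(U')$ at scale $r/\lambda$ to get
$\phi_0$. Convolve $\phi_0$ along $E^s_x$ with the normalized profile
$\eta(\cdot/\Lambda r)$ to get $\phi$. Convolve $\phi$ in the same way along
$E^u_x$ to get $\phi'$. We normalize each to have integral one. By local
linearity, $\EE^s(\phi_0-\phi)$ and $\EE^u(\phi-\phi')$ are negligible. Since
$\phi,\phi'\le Cr^{-d}/\Lambda$, Lemma~\ref{hopf} gives
$\|\A_N(\phi-\phi')\|_1\le C/\lambda$.

A translation by at most $b_2=\lambda^{-1/3}r$ changes $\phi_0$ by
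$O(\lambda^{-1/3})$ in $L^1$. Hence $\phi'$ is within $O(\lambda^{-1/3})$ of
$\int\phi_{y,b_2}\phi_0(y)\,dm(y)$. Apply Proposition~\ref{cells}, and note
that $\lambda^{-1/4}\le r^\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We check the hypotheses of Theorem~\ref{criterion}. Take $\phi$ from
Lemma~\ref{smear} with $U'=U$, and $n_0=\lceil C|\log r|\rceil$ with $C$ large.
Hypothesis (1) holds with $\delta=O(r^\kappa)$.

Let $F$ be as in (2). It is constant on a stable plaque unless the image of
that plaque meets $\partial U$ at some time $n>n_0$. Such images have diameter
$O(\vt^n)$, so the exceptional plaques have total measure
$O(\vt^{n_0})\le r^{d+1}$. Lemma~\ref{smear} now gives (2).

For (3), spread the mass of each point of $U\cap f^{-n}U$ uniformly over its
stable ball of radius $h=\min(1,cr\vt^{-n})$. By symmetry, the resulting
measure has density at most $C(r/h)^{d_s}$. It is carried by the preimage under
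$f^n$ of a ball of radius $2r$. Hence
\begin{equation}\label{short}
m_U(f^{-n}U)\le C(\vt^n+r).
\end{equation}
Summing over $\tau(U)\le n\le n_0$ gives (3). Finally, $\tau(U)\to\infty$ when
$U$ shrinks to a non-periodic point.
\end{proof}

\subsection{Periodic points}
At a periodic point the short returns do not disappear. They produce an
extremal index, as in the hyperbolic case~\cite{Hi,FFT}. With the next theorem,
the limit law is known at every point of $M$.

\begin{theorem}
Let $f$ be as in Theorem~\ref{main} and let $x$ have least period $p$. Let $B$
be the unit ball of $T_xM$, $L=Df^p_x$, and
\[
\Theta=\vol\Big(B\setminus\bigcup_{k\ge1}L^{-k}B\Big)\Big/\vol B .
\]
Then $0<\Theta<1$. For $t>0$, as the ball $U$ shrinks to its center $x$,
\[
m\big(\tau_U>t/m(U)\big)\to e^{-\Theta t},\qquad
m_U\big(\tau_U>t/m(U)\big)\to\Theta e^{-\Theta t}.
\]
\end{theorem}

\begin{proof}
Almost every vector eventually leaves $B$ forever, so $\Theta>0$. Small vectors
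return at once, so $\Theta<1$. Fix $K$ and apply Lemma~\ref{smear} to
$\Omega=B\setminus\bigcup_{k=1}^KL^{-k}B$. By \eqref{short}, $U'$ differs from
$U\cap\{\tau_U>n_0\}$ by a set of $m_U$-measure $O(\vt^K)+o(1)$.

As in the previous proof, hypothesis (2) of Theorem~\ref{criterion} holds with
$m_{U'}$ in place of $m_U$. By \eqref{spread}, the $m_{U'}$-probability of no
visit to $U$ during $(n_0,k]$ is $m(\tau_U>k)+o(1)$, uniformly in $k\ge n_0$.
Letting $r\to0$ and then $K\to\infty$, we obtain
\[
m_U(\tau_U>k)=\Theta\,m(\tau_U>k)+o(1)
\]
uniformly in $k\ge n_0$. Since $n_0\,m(U)\to0$, both limits follow from
\eqref{recursion}.
\end{proof}

\subsection{The logarithm law}
Finally, orbits equidistribute in a ball almost as soon as its volume allows.

\begin{theorem}
Let $f$ be as in Theorem~\ref{main}. For every ball $U$ of radius $r<r_0$ and
every $n\ge1$,
\[
\Big\|\frac{\A_n\1_U}{m(U)}-1\Big\|_1\le
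Cr^\kappa+C\Big(\frac{|\log r|}{n\,m(U)}\Big)^{1/2}.
\]
For every $x\in M$ and almost every $y$,
\[
\lim_{r\to0}\frac{\log\tau_{B(x,r)}(y)}{-\log r}=d .
\]
\end{theorem}

\begin{proof}
We may assume $n\,m(U)\ge1$. Take $\phi_0,\phi$ from Lemma~\ref{smear}.
Cutting time into blocks of length $N$ gives
$\|\A_n\phi-1\|_1\le Cr^\kappa+2N/n\le Cr^\kappa$. The inequality follows by
applying Lemma~\ref{hopf} to $\phi_0-\phi$. The logarithm in that lemma is
$O(|\log r|)$ if $n\le r^{-2d}$, and for larger $n$ the whole term is
$O(r^\kappa)$.

For $h>0$, the inequality shows that $m(\tau_U>r^{-d-h})$ is at most a positive
power of $r$. Trivially $m(\tau_U\le r^{-d+h})\le Cr^h$. Apply the
Borel--Cantelli lemma along $r=2^{-k}$, and use monotonicity in $r$.
\end{proof}

\end{document}
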